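\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linktocpage]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

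\title[The isomorphism problem for smooth projective surfaces]
{Undecidability of the isomorphism problem\\ for smooth projective surfaces\\ over nonclosed fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no algorithm decides whether two smooth projective rational surfaces over $\bQ$ are isomorphic over $\bQ$, even when one of the two is fixed. The same holds over every field of characteristic $\ne2$ which is not separably closed, real closed, or algebraic over a finite field.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sec:intro}

Let $k$ be a field. The \emph{isomorphism problem} over $k$ asks for an algorithm which takes the equations of two varieties and decides whether they are isomorphic over $k$. Totaro asked whether this problem might be undecidable, see \cite{Poo11,Poo14}. Poonen's survey \cite{Poo14} states it over $\ol\bQ$ and records that the answer was not known over any field.

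We consider the problem for smooth projective surfaces, over a field satisfying the following condition:
\begin{equation}
\label{eq:field}\tag{$*$}
\begin{gathered}
\chr k\ne2,\quad k\text{ is not algebraic over a finite field, and}\\
k\text{ has finite separable extensions of arbitrarily large degree.}
\end{gathered}
\end{equation}
By the Artin--Schreier theorem, the second line excludes only the separably closed and the real closed fields. Thus \eqref{eq:field} holds for $\bQ$ and all number fields, for $\bQ_p$, for $\bC(t)$, and for $\bF_p(t)$ with $p$ odd.

Theorem~\ref{thm:main}, our main result, attaches to each word $W$ in the generators of a finitely presented group $Q$ a smooth projective rational surface $X_W$ over $k$. Its equations are computed from $W$, and
\begin{displaymath}
X_W\simeq X_{W'}\ \text{ over }k\quad\Longleftrightarrow\quad W=W'\ \text{ in }Q.
\end{displaymath}
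So the isomorphism problem for smooth projective surfaces is undecidable over every such field. One does not expect the dimension to be lowered. For smooth projective curves over a number field the problem is decidable in genus $\ne1$, and also in genus $1$ if Tate--Shafarevich groups are finite.

The proof uses the Galois group of $k$. It does not settle the case of smooth surfaces over $\ol\bQ$, and we explain why in Section~\ref{sec:complements}.

\medskip

The surfaces $X_W$ are blowups of one surface $S$. Its automorphism group acts on the tangent planes at two points, and we arrange that the resulting subgroup of $\PGL_2\times\PGL_2$ has undecidable membership problem. Blowups at clusters of infinitely near points lying in the same orbit are isomorphic. The difficulty is the converse. Our surfaces have infinitely many $(-1)$-curves, and an isomorphism between two blowups of $S$ has no evident reason to descend to $S$.

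We overcome this in two steps. First, we give $S$ an involution $\sigma$ which acts trivially on the Picard group, and we only blow up its fixed points. Then $\sigma$ is determined by the abstract surface, and so are its fixed curves. Second, we prove in Theorem~\ref{thm:rigid} that the exceptional divisor over a closed point of large degree on a fixed curve is determined as well.

\smallskip

On the positive side, over $\ol\bQ$ the problem is decidable for smooth curves, see \cite{BGGP05,Yas21}, and for varieties of general type by an argument of Totaro \cite[Rem.~12.3]{Poo14}. Yasuda \cite{Yas21} proved decidability for one-dimensional projective schemes, for smooth projective varieties with big anticanonical class, and for K3 surfaces with finite automorphism group. Truong \cite{Tru18} treated maps of bounded degree. On the negative side, Poonen \cite{Poo11} showed that one cannot decide whether a variety has an automorphism sending a given point into a given subvariety.

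The idea of cutting out a subgroup of $\Aut S$ by blowing up points on an invariant rational curve is due to Lesieutre \cite{Les18}. Dinh--Oguiso \cite{DO19} applied it to a fixed curve of a central involution of a K3 surface, where descent follows from the uniqueness of the minimal model. Rational surfaces lack this tool. Dinh--Oguiso--Yu--Zhou \cite{DOYZ26} recently got around this, for the question of finite generation of the automorphism group, by blowing up a transcendental point.

To build $S$ we use the periods of anticanonical pairs \cite{Loo81,GHK15b} and the elementary transformations underlying cluster mutations \cite{GHK15a}. As in Blanc's work \cite{Bla08}, several birational maps can be made regular at once because they fix an anticanonical curve pointwise. The group theory is a variant of Mihailova's construction \cite{Mih58}.

\smallskip

Section~\ref{sec:involutions} studies rational surfaces with a Picard-trivial involution and proves the descent theorem. In Section~\ref{sec:pairs} we construct such surfaces with a prescribed action on two tangent planes, and we compute their automorphism groups up to finite index. Section~\ref{sec:undecidability} contains the group theory and the proof of Theorem~\ref{thm:main}. Section~\ref{sec:complements} discusses the family formed by the $X_W$ and the role of the ground field.

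All fields in this paper have characteristic different from $2$.

\section{Rational surfaces with a Picard-trivial involution}
\label{sec:involutions}

\subsection{Notations}

A surface over $k$ is smooth, projective and geometrically integral. We write $\ol V$ for the base change of $V$ to an algebraic closure. A \emph{ruling} is a morphism to $\bP^1$ whose general fiber is $\bP^1$. We use the same letter for a divisor class and for its pullback to a blowup.

Let $\Aut^\tau(\ol V)$ be the group of automorphisms acting trivially on $\Pic\ol V$. An irreducible curve of negative self-intersection is the only effective divisor in its class, so it is preserved by $\Aut^\tau(\ol V)$.

The fixed locus of an involution is a disjoint union of smooth curves, called the \emph{fixed curves}, and of isolated points. The eigenvalues of the differential are $(1,-1)$ along a fixed curve and $(-1,-1)$ at an isolated point.

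\begin{definition}
A \emph{$\sigma$-surface} is a geometrically rational surface $V$ with an involution $\sigma\ne1$ such that $\Aut^\tau(\ol V)=\{1,\sigma\}$.
\end{definition}

\begin{lemma}\label{lem:sigma}
\begin{enumerate}
\item Any isomorphism between the underlying surfaces of two $\sigma$-surfaces commutes with the involutions. In particular, it sends fixed curves to fixed curves.
\item The blowup of a $\sigma$-surface at a finite \'etale subscheme of the fixed locus is a $\sigma$-surface. An exceptional curve is a fixed curve iff it lies over an isolated fixed point.
\end{enumerate}
\end{lemma}

\begin{proof}
An isomorphism identifies the groups $\Aut^\tau$, which gives (1). In (2), the involution lifts and preserves each exceptional curve, so it is still Picard-trivial. Conversely, a Picard-trivial automorphism of the blowup preserves each exceptional curve, so it descends to an element of $\Aut^\tau(\ol V)$. The last claim follows from the description of the eigenvalues.
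\end{proof}

\subsection{Rulings}

In this subsection the ground field is algebraically closed.

\begin{lemma}\label{lem:sections}
Let $V\to\bP^1$ be a ruling of a $\sigma$-surface, and let $C$ be a fixed curve which is not contained in a fiber. Then $C$ is a section, and there is a second fixed curve $B\ne C$ which is a section.
\end{lemma}

\begin{proof}
The involution preserves the class of a fiber, so it acts on the base. This action is trivial because $C$ dominates the base. Since $\sigma$ preserves each component of each reducible fiber, it descends to a relatively minimal model $\bF_n\to\bP^1$.

If $\sigma$ were trivial on a fiber of $\bF_n$, both eigenvalues of its differential would be $1$ there, which is impossible. So $\sigma$ has exactly two fixed points on every fiber, with eigenvalue $-1$ in the direction of the fiber. Its fixed locus on $\bF_n$ is therefore an \'etale double cover of $\bP^1$, that is, a disjoint union of two sections.
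\end{proof}

The next lemma is the surface case of the Miyaoka--Mori bound \cite{MM86}, in the form we need.

\begin{lemma}\label{lem:adjunction}
Let $L$ be a nef divisor on a rational surface $V$ with $K_V\cdot L<0$. Then there is a class $N$, which is either the fiber of a ruling or the pullback of a line under a birational morphism $V\to\bP^2$, such that
\begin{displaymath}
L\cdot N\le \frac{3L^2}{-K_V\cdot L}.
\end{displaymath}
\end{lemma}

\begin{proof}
Let $A$ be an ample $\bQ$-divisor with $K_V\cdot A<0$. We run the minimal model program with scaling of $A$. Let $t_1>0$ be the least number for which $K_V+t_1A$ is nef. By the cone theorem, $K_V+t_1A$ vanishes on a $K_V$-negative extremal ray. If this ray is spanned by a $(-1)$-curve, contract it and repeat with the pushforward of $A$, which is ample. We obtain numbers $t_1\ge\dots\ge t_s=t>0$, and the last ray is spanned by a line in $\bP^2$ or by a fiber of some $\bF_n$. Let $N$ be its pullback to $V$. Then $tA\cdot N=-K_V\cdot N\le3$.

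Since $t\le t_i$, the pushforward of $K_V+tA$ is nonpositive on each contracted curve. So $K_V+tA$ is the sum of a nef and an effective divisor, and $(K_V+tA)\cdot A\ge0$. This gives
\begin{displaymath}
A\cdot N\le \frac3t\le \frac{3A^2}{-K_V\cdot A}.
\end{displaymath}
Now take $A=L+\epsilon H$ with $H$ ample and $0<\epsilon\ll1$. We have $L\cdot N\le A\cdot N$, and the claim follows because $L\cdot N$ is an integer.
\end{proof}

\subsection{Blowups at closed points of large degree}

It is classical that closed points of large degree enter birational maps between minimal rational surfaces only through elementary transformations of conic bundles, see \cite{Isk96}. In our situation, the fixed curves rule out these transformations too.

\begin{theorem}\label{thm:rigid}
Let $V$ be a $\sigma$-surface over $k$ and let $C\simeq\bP^1_k$ be a fixed curve. Choose an integer $n\ge\rk\Pic\ol V$ such that $|B^2|\le n$ for all fixed curves $B\subset\ol V$. Let $\xi,\xi'\in C$ be separable closed points of the same degree $\mu\ge9n^2$. Then every $k$-isomorphism
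\begin{displaymath}
\phi\colon\Bl_\xi V\to\Bl_{\xi'}V
\end{displaymath}
is induced by an automorphism of $V$ which sends $\xi$ to $\xi'$.
\end{theorem}

\begin{proof}
Let $E$ and $E'$ be the exceptional divisors, and put $G=\phi^*E'$. Both $E$ and $G$ are irreducible over $k$, and geometrically each is a union of $\mu$ disjoint $(-1)$-curves. We have to show that $G=E$. Suppose not.

By Lemma~\ref{lem:sigma}, $\phi$ sends fixed curves to fixed curves. On either blowup, the strict transform of $C$ is the only fixed curve with self-intersection less than $-n$. So $\phi$ matches these two strict transforms. It follows that
\begin{displaymath}
G^2=-\mu,\qquad (K_V+E)\cdot G=-\mu,\qquad (C-E)\cdot G=\mu,\qquad B\cdot G=0
\end{displaymath}
for all fixed curves $B\ne C$.

Let $L\subset V$ be the image of $G$. The Galois group permutes the geometric points of $\xi$ transitively, so $L$ has the same multiplicity $m\ge0$ at all of them. Thus $G=L-mE$, and
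\begin{equation}\label{eq:numbers}
L^2=\mu(m^2-1),\qquad -K_V\cdot L=C\cdot L=\mu(m+1),\qquad B\cdot L=0.
\end{equation}
If $m=0$ then $\ol V$ contains $\mu$ disjoint $(-1)$-curves, contradicting $\mu>\rk\Pic\ol V$. So $m\ge1$. The $\mu$ geometric components of $L$ are conjugate, so each has intersection number $L^2/\mu\ge0$ with $L$. Hence $L$ is nef. Lemma~\ref{lem:adjunction} gives a class $N$ on $\ol V$ with
\begin{displaymath}
L\cdot N\le3(m-1).
\end{displaymath}

We claim that there is a class $N'$ with
\begin{equation}\label{eq:Nprime}
(N')^2\ge1,\qquad 0\le L\cdot N'\le3n(m-1).
\end{equation}
If $N$ is the pullback of a line, take $N'=N$. Otherwise $N$ is the fiber of a ruling. The curve $C$ is not contained in a fiber, since $L$ is nef and $L\cdot C>L\cdot N$. By Lemma~\ref{lem:sections} there is a fixed section $B\ne C$. Take $N'=B+nN$. Then $(N')^2=B^2+2n\ge1$, and $L\cdot N'=nL\cdot N$ by \eqref{eq:numbers}. This proves the claim.

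Now apply the Hodge index theorem. If $m=1$ then $L\cdot N'=0$ and $L^2=0$, so $L$ is numerically trivial, which is absurd. If $m\ge2$ then \eqref{eq:numbers} and \eqref{eq:Nprime} give
\begin{displaymath}
\mu(m^2-1)\le L^2\,(N')^2\le(L\cdot N')^2\le9n^2(m-1)^2.
\end{displaymath}
So $\mu<9n^2$, a contradiction.
\end{proof}

\section{Anticanonical pairs with prescribed automorphisms}
\label{sec:pairs}

In this section the ground field is $k_0=\bQ$ or $k_0=\bF_p(t)$. A \emph{prime} of $k_0$ is a prime number, resp.\ a monic irreducible polynomial. A bar denotes base change to an arbitrary algebraically closed field $\Omega\supset k_0$.

\subsection{Charts and shears}

Consider the torus with coordinates $(u,w)$, and put $v=w^2/u$. Let $T$ be the smooth projective toric surface whose rays, written as $(\operatorname{ord}u,\operatorname{ord}w)$, are
\begin{displaymath}
\pm(1,0),\quad\pm(2,1),\quad\pm(1,1),\quad\pm(0,1).
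\end{displaymath}
It is the minimal resolution of the double cover $w^2=uv$ of $\bP^1\times\bP^1$. Its boundary is a cycle of eight curves, with self-intersections alternately $-2$ and $-1$.

The involution $\sigma(u,w)=(u,-w)$ has as its fixed locus the four boundary $(-1)$-curves. We call them the \emph{sides}. The two \emph{horizontal} sides correspond to the rays $\pm(0,1)$. They lie over $v=0$ and $v=\infty$, and are sections of the ruling $u\colon T\to\bP^1$. We call them the bottom and the top side. The two \emph{vertical} sides correspond to $\pm(2,1)$ and are sections of the ruling $v$. The \emph{interior} of a side is its one-dimensional torus orbit. The maps $(u,w)\mapsto(v,w)$ and $(u,w)\mapsto(u^{-1},w^{-1})$ are automorphisms of $T$.

\begin{definition}
A \emph{chart} of a triple $(Y,D,\sigma)$ is a $\sigma$-equivariant morphism $c\colon Y\to T$ which is the blowup of a finite \'etale subscheme of the interiors of the sides, and for which $D$ is the strict transform of the boundary. The geometric points of this subscheme are the \emph{centers} of $c$. A \emph{pair} is a triple which admits a chart.
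\end{definition}

For a pair one has $D\in|-K_Y|$. If we blow up further interior points of the sides of $Y$, then $c$ remains a chart, provided that these points avoid the exceptional curves of $c$.

\begin{lemma}\label{lem:pair-sigma}
If a chart of $Y$ has a center on a horizontal side and a center on a vertical side, then $Y$ is a $\sigma$-surface.
\end{lemma}

\begin{proof}
The group $\Pic\ol Y$ is generated by the components of $D$ and the exceptional curves, and $\sigma$ preserves all of these. Conversely, an element of $\Aut^\tau(\ol Y)$ preserves them all. So it descends to an automorphism of $\ol T$ preserving each boundary component, which is translation by an element of the torus. It fixes the two centers, so it preserves $u$ and $v$. Hence it sends $w$ to $\pm w$.
\end{proof}

\begin{definition}
Fix a chart $c\colon Y\to T$. A function $P\in k_0(u)$ of degree $d\ge1$ is \emph{admissible} if it has $d$ distinct zeros and $d$ distinct poles, none of which is $0$, $\infty$, or the value of $u$ at a center of $c$. The \emph{shear} by $P$ is the birational map
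\begin{displaymath}
e_P(u,w)=(u,\,P(u)\,w).
\end{displaymath}
Let $Z_P\subset D$ consist of the poles of $P$ on the bottom side and the zeros of $P$ on the top side, and let $Y_P=\Bl_{Z_P}Y$. Write $F$ for the fiber class of $u$, and put
\begin{displaymath}
r=dF-\sum_{z\in Z_P}E_z\in\Pic\ol Y_P.
\end{displaymath}
The analogous class on $Y_{1/P}$ is also denoted by $r$.
\end{definition}

Exchanging $u$ and $v$ gives shears $f_R(v,w)=(v,R(v)w)$, whose base points lie on the vertical sides. Lemmas~\ref{lem:shear} and~\ref{lem:generic} apply to them as well.

\begin{lemma}\label{lem:shear}
Let $P$ be admissible.
\begin{enumerate}
\item The map $e_P\circ c$ is a chart of $Y_P$.
\item Suppose that $P(0)=P(\infty)=1$. Then $e_P$ induces an isomorphism $Y_P\to Y_{1/P}$ which is the identity on $D$. For $L\in\Pic\ol Y$ one has
\begin{displaymath}
(e_P)_*L=L+(L\cdot F)\,r,\qquad (e_P)_*r=-r.
\end{displaymath}
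\end{enumerate}
\end{lemma}

\begin{proof}
Over the open subset of $\bP^1$ where $P$ is invertible, $e_P$ is an automorphism, acting on the fiber $u=a$ of $T$ by the element $(1,P(a))$ of the torus. This includes $a=0,\infty$. Over a zero or a pole of $P$, it is the elementary transformation which blows up the point of $Z_P$ and contracts the fiber to the point of $Z_{1/P}$. So $e_P$ is an isomorphism $T_P\to T_{1/P}$. It commutes with $\sigma$ and preserves each boundary component. It sends the centers of $c$ to distinct interior points of the sides, away from $Z_{1/P}$. This proves (1).

The map $e_P$ is the identity on the horizontal sides. Under the assumption of (2), it is also the identity on the fibers of $T$ over $0$ and $\infty$, hence on the whole boundary. So it fixes the centers of $c$ and lifts to an isomorphism $Y_P\to Y_{1/P}$.

We have $(e_P)_*E_z=F-E_{z'}$, where $z'\in Z_{1/P}$ lies in the same fiber as $z$. Summing over the $2d$ points $z$ gives $(e_P)_*r=-r$. The group $\Pic\ol Y$ is generated by the components of the fibers and by the bottom side $D_0$. The classes of the components of the fibers are preserved. The pullback of $D_0$ is its strict transform plus the $d$ curves $E_z$ over the poles of $P$, and the strict transform is preserved. This gives $(e_P)_*D_0=D_0+r$.
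\end{proof}

\subsection{Periods}

For a pair $Y$, consider the restriction homomorphism
\begin{displaymath}
\res\colon\Pic\ol Y\to\Pic\ol D.
\end{displaymath}
Its kernel does not depend on $\Omega$. Let $\Pic^0\ol D\simeq\Omega^*$ be the group of line bundles of degree $0$ on each component, and let $D^\perp\subset\Pic\ol Y$ be its preimage. The map $D^\perp\to\Omega^*$ is the period point of the pair, see \cite{Loo81,GHK15b}.

We recall two facts about a cycle of rational curves. Let $y$ be a coordinate on one component, with the nodes at $y=0,\infty$. Then a divisor $\sum n_zz$ of degree $0$ in the interior of this component has class $\prod y(z)^{n_z}\in\Omega^*$, up to an inversion which depends only on the orientation. Also, an automorphism of $\ol D$ preserving each of the eight components acts trivially on $\Pic^0\ol D$.

\begin{definition}
A pair is \emph{generic} if $\res$ is injective.
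\end{definition}

In a chart of a generic pair, a fiber $u=a$ with $a\ne0,\infty$ contains at most one center. Otherwise its strict transform would be disjoint from $D$.

\begin{example}\label{ex:Y0}
Let $Y_0$ be the blowup of $T$ at the point $u=1$ of the bottom side and the point $u=\varpi$ of the top side, where $\varpi$ is a prime. Then $D^\perp$ is generated by $F-E_1-E_2$, whose period is $\varpi^{\pm1}$. So $Y_0$ is generic.
\end{example}

The next lemma prescribes finitely many jets of a shear while controlling the relations among the periods.

\begin{lemma}\label{lem:generic}
Fix a chart of a pair $Y$. Let $\fm$ be an effective divisor on $\bP^1$ whose support consists of $k_0$-points and contains $0$ and $\infty$. Let $\eta$ be an invertible function on $\fm$. Then there is an admissible $P$ with $P|_\fm=\eta$, whose zeros and poles avoid any given finite set, such that on $Y_P$ one has
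\begin{displaymath}
\ker(\res)\subset\Pic\ol Y+\bZ r,\qquad \res(r)=\big(\eta(0)/\eta(\infty)\big)^{\pm1}\in\Pic^0\ol D.
\end{displaymath}
\end{lemma}

\begin{proof}
We may take $\Omega=\ol k_0$. The second formula holds for any admissible $P$ with $P|_\fm=\eta$. Indeed, representing $dF$ by the fibers over the zeros of $P$ shows that $\res(r)$ is the class of the divisor of $P$ on the bottom side.

Let $\Lambda\subset\Pic\ol D$ be the subgroup generated by $\res(\Pic\ol Y)$, by $\eta(0)/\eta(\infty)$, and by the point $u=1$ of the bottom side. It is finitely generated, so there is a prime $\varpi\in\Omega^*$ with no nontrivial power in $\Lambda$. Let $K/k_0$ be a finite separable extension over which the centers of the chart are defined, as are the separable points of the finite set to be avoided.

Enlarge $\fm$, extending $\eta$, so that the following hold. One point has multiplicity $2$, all other multiplicities are odd and invertible in $k_0$, and the degree is a prime number $d\ge5$. Let $M$ be a binary form of degree $d$ with divisor $\fm$. The restriction map from forms of degree $d$ to $\fm$ is surjective. So we can choose forms $A_0,B_0$ of degree $d$ over $k_0$, not vanishing at any point of $\fm$, such that $A_0/B_0=\eta$ on $\fm$ and the product of the roots of $B_0$ is $\varpi$. The last condition involves only the values of $B_0$ at $0$ and $\infty$.

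The map $B_0/M\colon\bP^1\to\bP^1$ has degree $d$ and is tamely ramified over $\infty$, with ramification indices the multiplicities of $\fm$. A power of a generator of inertia is a transposition. A transitive group of prime degree containing a transposition is the symmetric group, so the geometric monodromy group is $S_d$. Now apply Hilbert's irreducibility theorem, in the form that a separable Hilbert subset of $K$ contains infinitely many elements of $k_0$ \cite[Chs.~12, 13]{FJ08}. It gives $\lambda\in k_0$ such that $B=B_0+\lambda M$ is separable with Galois group $S_d$ over $K$. In the same way we find $A=A_0+\lambda'M$ with Galois group $S_d$ over the splitting field of $B$ over $K$. Put $P=A/B$. It is admissible, and $AB$ has Galois group $S_d\times S_d$ over $K$.

Suppose that $L-\sum m_zE_z$ lies in $\ker(\res)$, with $L\in\Pic\ol Y$. Then the class of $\sum m_zz$ on $\ol D$ is Galois invariant over $K$. Apply the transposition of two roots $z,z'$ of $A$, or of $B$. We get $(z/z')^{m_z-m_{z'}}=1$. If $z/z'$ were a root of unity, it would lie in an abelian extension of $K$ and be fixed by the alternating group. This is impossible, as some even permutation fixes $z$ and moves $z'$. So $m_z=m_{z'}$.

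Our class therefore has the form
\begin{displaymath}
L'+mr-m'\sum_{B(z)=0}E_z,\qquad L'\in\Pic\ol Y.
\end{displaymath}
Restricting to $\ol D$ gives $\varpi^{m'}\in\Lambda$, so $m'=0$.
\end{proof}

\subsection{Rulings with prescribed tangent lines}

Let $c$ be a chart of a generic pair, with a center at $u=a$ on a horizontal side. The fiber $u=a$ is the union of the exceptional curve $E$ and the strict transform $E'$ of the original fiber. We call $x=E\cap E'$ a \emph{node} of the chart. It does not lie on $D$.

If the center is on the bottom side, then $w$ and $s=(u-a)/w$ are local coordinates at $x$, with $E=\{w=0\}$ and $E'=\{s=0\}$. In these coordinates
\begin{equation}\label{eq:local}
\sigma(w,s)=(-w,-s),\qquad e_P(w,s)=\big(P(u)\,w,\ P(u)^{-1}s\big).
\end{equation}
So $x$ is an isolated fixed point of $\sigma$. For admissible $P$, the shear $e_P$ is a local automorphism at $x$, with eigenvalues $P(a)^{\pm1}$ along the two branches of the fiber. The same holds for a center on the top side, by the symmetry $(u,w)\mapsto(u^{-1},w^{-1})$.

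Let $x_1,x_2$ be the two nodes of the pair $Y_0$ of Example~\ref{ex:Y0}. A blowup at points of $D$ does not change the tangent planes $T_{x_1}$ and $T_{x_2}$.

\begin{proposition}\label{prop:charts}
For $i=1,2$ and $j=1,\dots,q$, let $\{\ell_{ij},\ell'_{ij}\}$ be two distinct lines in $T_{x_i}$ defined over $k_0$. Then there is a generic pair $Y$, obtained from $Y_0$ by blowing up at least five points on each vertical side, with charts $c_1,\dots,c_q$ having the following property. The points $x_1,x_2$ are nodes of every $c_j$, and the branches at $x_i$ of the fiber of $u\circ c_j$ are tangent to $\ell_{ij}$ and $\ell'_{ij}$.
\end{proposition}

\begin{proof}
Consider a generic pair with a chart $c$ in which $x_1,x_2$ are nodes over opposite horizontal sides. Let $(\ell_i,\ell'_i)$ be the tangent lines to $(E,E')$ at $x_i$. We describe two operations, each producing another generic pair with such a chart.

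\emph{Exchanging $\ell_i$ and $\ell_i'$.} Say the two centers are $u=a$ on the bottom side and $u=b$ on the top side. Then $a\ne b$, and these two fibers contain no other centers. Put $P=(u-b)/(u-a)$. Apply Lemma~\ref{lem:shear}(1) to the surface obtained by contracting the two exceptional curves. It shows that $e_P\circ c$ is a chart of the same pair. It has the same ruling, with the roles of $E$ and $E'$ exchanged at both nodes.

\emph{Replacing $\ell'_i$ by arbitrary lines $\ell''_i\ne\ell_i$.} Blow up the base points of a shear $f_R$ and pass to the chart $f_R\circ c$. The new ruling is $u'=uR(v)^2$. At the node over the bottom side we have $v=w^2/u$, so
\begin{displaymath}
u'-aR(0)^2=R(0)^2\,w\,\Big(s+2\frac{R'(0)}{R(0)}\,w+O(w^3)\Big).
\end{displaymath}
Thus the point is still a node, with the same exceptional curve $E$. A suitable value of $R'(0)/R(0)$ makes the second branch tangent to any given line other than the tangent to $E$. The node over the top side is governed in the same way by the logarithmic derivative of $R$ at $\infty$.

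These conditions leave $R(0)$ and $R(\infty)$ free. Choose $R(0)/R(\infty)$ to be a prime with no nontrivial power in the image of $\res$ for the present pair. Then take $R$ from Lemma~\ref{lem:generic} with $\fm=2\cdot0+2\cdot\infty$. A class in the new kernel has the form $L+mr$. The choice of the prime forces $m=0$, and then $L=0$. So the new pair is generic. We choose the new points off the exceptional curves of all the earlier charts, so that those remain charts.

To obtain $c_j$, label the prescribed lines so that $\ell_{ij}\ne\ell_i$, and perform the steps
\begin{displaymath}
(\ell_i,\ell_i')\ \to\ (\ell_i,\ell_{ij})\ \to\ (\ell_{ij},\ell_i)\ \to\ (\ell_{ij},\ell'_{ij}).
\end{displaymath}
Starting from $Y_0$, do this for $j=1,\dots,q$ in turn. Each function $R$ has degree at least five.
\end{proof}

\subsection{The automorphism group}

Fix bases of $T_{x_1}$ and $T_{x_2}$. For a birational map $g$ which is a local automorphism at both points, write $\delta(g)$ for the pair of its differentials. Our convention for commutators is $[g,h]=g^{-1}h^{-1}gh$.

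\begin{construction}\label{con:S}
Let $g_1,\dots,g_q\in\SL_2(k_0)\times\SL_2(k_0)$, $q\ge1$, be elements both of whose components are diagonalizable over $k_0$. Choose two distinct eigenlines for each component, and let $Y$ and $c_1,\dots,c_q$ be given by Proposition~\ref{prop:charts}. Put $u_j=u\circ c_j$, with fiber class $F_j$.

For each $j$ we choose an admissible function $P_j$ for the chart $c_j$, of some degree $d_j\ge5$, with $P_j(0)=P_j(\infty)=1$. Let $e_j$ be the corresponding shear, viewed as a birational map of $Y$. The values $u_j(x_1)$ and $u_j(x_2)$ are distinct, nonzero and finite. By \eqref{eq:local} we can prescribe $P_j$ at these two values so that $\delta(e_j)=g_j$.

Let $Z_j^+=Z_{P_j}$ and $Z_j^-=Z_{1/P_j}$. We choose the $P_j$ in turn, applying Lemma~\ref{lem:generic} to the blowup of $Y$ at $Z_1^+\cup\dots\cup Z_{j-1}^+$. We make the $2q$ sets $Z_j^\pm$ pairwise disjoint, and disjoint from the exceptional curves of all the charts.

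For $\epsilon\in\{\pm\}^q$ let $S_\epsilon$ be the blowup of $Y$ at $\bigcup_jZ_j^{\epsilon_j}$, and let $r_j\in\Pic\ol S_\epsilon$ be the class $r$ attached to $P_j$. Put $S=S_{(+,\dots,+)}$. Since $Y$ is generic and $\res(r_j)$ is trivial, Lemma~\ref{lem:generic} gives by induction
\begin{equation}\label{eq:kernel}
\ker\big(\res\colon\Pic\ol S\to\Pic\ol D\big)=\bZ r_1+\dots+\bZ r_q.
\end{equation}

Let $\epsilon'$ be obtained from $\epsilon$ by changing the $j$th sign. By Lemma~\ref{lem:shear}(2), $e_j$ is the identity on $D$, so it fixes the points of $Z_l^\pm$ for $l\ne j$. Hence
\begin{displaymath}
e_j^{\epsilon_j}\colon S_\epsilon\to S_{\epsilon'}
\end{displaymath}
is an isomorphism. Every edge path in the cube $\{\pm\}^q$ thus defines an isomorphism. Let $\Gamma\subset\Aut S$ be the group given by the loops based at $(+,\dots,+)$.
\end{construction}

\begin{theorem}\label{thm:aut}
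The surface $S$ is a $k_0$-rational $\sigma$-surface, and $x_1,x_2$ are isolated fixed points of $\sigma$. The group $\Gamma$ is defined over $k_0$ and fixes $x_1$ and $x_2$. Moreover:
\begin{enumerate}
\item $\delta(\Gamma)$ is contained in $\langle g_1,\dots,g_q\rangle$ and contains all the commutators $[g_j,g_l]$.
\item $\Gamma$ has finite index in $\Aut\ol S$.
\end{enumerate}
\end{theorem}

\begin{proof}
The first assertions follow from Lemma~\ref{lem:pair-sigma} and \eqref{eq:local}. Each element of $\Gamma$ is a word in the $e_j$, and the loop around a square face of the cube gives $[e_j,e_l]$. This proves (1).

For (2) we use Noether's method of lowering the degree. On $S$ the four sides have self-intersection less than $-2$, and the other components of $D$ have self-intersection $-2$. So the components of $D$ span a negative definite lattice, and $D$ is the only member of $|-K_{\ol S}|$. The automorphisms preserving each component of $D$ therefore form a subgroup of finite index. Let $g$ be one of them.

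The space $\Pic\ol S\otimes\bQ$ is the direct sum of $D^\perp\otimes\bQ$ and the span of the components of $D$. The map $g^*-1$ kills the second summand. It sends $D^\perp$ into $\ker(\res)$, because $g$ acts trivially on $\Pic^0\ol D$. Let $H$ be an ample class on $Y$. By \eqref{eq:kernel},
\begin{displaymath}
g^*H\in H+\bQ r_1+\dots+\bQ r_q.
\end{displaymath}

We claim that any nef class $H'=H+\sum n_jr_j\in\Pic\ol S_\epsilon$ with $(H')^2=H^2$ is carried to $H$ by an edge path. The coefficient $n_j$ is the intersection number of $H'$ with an exceptional curve over $Z_j^{\epsilon_j}$, so it is a nonnegative integer. We argue by induction on $\sum n_j$, and we may assume that this sum is positive. We have
\begin{displaymath}
0=(H')^2-H^2=\sum_jn_j\,(H'+H)\cdot r_j,\qquad H\cdot r_j=d_j\,H\cdot F_j>0.
\end{displaymath}
So $H'\cdot r_j<0$ for some $j$. Note that $r_j^2=-2d_j$, and that $e_j^{\epsilon_j}$ preserves the exceptional curves over $Z_l^{\epsilon_l}$ for $l\ne j$. The formulas of Lemma~\ref{lem:shear}(2), applied to $H$ and to each $r_l$, then give
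\begin{displaymath}
(e_j^{\epsilon_j})_*H'=H'+\frac{H'\cdot r_j}{d_j}\,r_j.
\end{displaymath}
This is a nef class of the same form on $S_{\epsilon'}$, with a smaller sum of coefficients. The claim follows.

Applying the claim to $g^*H$, we find an edge path $h\colon S\to S_\epsilon$ such that $hg^{-1}$ carries $H$ to $H$. So $hg^{-1}$ descends to an automorphism $\alpha$ of $\ol Y$ preserving $H$. There are finitely many such $\alpha$: they act on $\Pic\ol Y$ through a finite group by the Hodge index theorem, and $\Aut^\tau(\ol Y)=\{1,\sigma\}$. For each of the finitely many $\epsilon$, the paths $h$ form a single coset of $\Gamma$. Hence $g=\alpha^{-1}h$ lies in one of finitely many cosets of $\Gamma$.
\end{proof}

\section{Undecidability}
\label{sec:undecidability}

\subsection{Fiber products of free groups}

Mihailova \cite{Mih58} encoded the word problem of a group as the membership problem for a fiber product of two free groups. We adapt this to the two inclusions of Theorem~\ref{thm:aut}(1).

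Let $Q=\langle y_1,\dots,y_n\mid R_1,\dots,R_m\rangle$ be a finitely presented group. Choose elements
\begin{displaymath}
a_0,a_0',a_1,a_1',\dots,a_n,a_n'\in\SL_2(k_0)
\end{displaymath}
which are diagonalizable over $k_0$ and freely generate a free group $\Phi$. For instance, fix $4n+4$ distinct eigenlines and a prime $\varpi$, and take the eigenvalues $\varpi^{\pm e}$ with $e\gg0$. Freeness follows by ping-pong on the $\varpi$-adic projective line. Since $\Phi$ is torsion free, it embeds in $\PGL_2(k_0)$.

Put $b_i=[a_i,a_i']$. For a word $W$ in $y_1,\dots,y_n$, let $W(b)\in\Phi$ be the result of substituting $b_i$ for $y_i$, and define
\begin{displaymath}
\gamma_W=[W(b),b_0]\in\Phi.
\end{displaymath}
Put $\tau_0=1$ and $\tau_j=R_j(b)$ for $1\le j\le m$. Let $g_1,\dots,g_q$ be the list of all elements
\begin{equation}\label{eq:generators}
(\tau_j^{-1}a\,\tau_j,\ a)\in\Phi\times\Phi,\qquad 0\le j\le m,\quad a\in\{a_0,a_0',\dots,a_n,a_n'\}.
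\end{equation}
Their components are diagonalizable over $k_0$.

\begin{lemma}\label{lem:group}
For two words $W,W'$ put $\gamma=(\gamma_{W'}\gamma_W^{-1},1)\in\Phi\times\Phi$.
\begin{enumerate}
\item If $W=W'$ in $Q$, then $\gamma$ lies in the group generated by the commutators $[g_j,g_l]$.
\item If $W\ne W'$ in $Q$, then no positive power of $\gamma$ lies in $\langle g_1,\dots,g_q\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Among the commutators are the elements $(\tau_j^{-1}b_i\tau_j,\,b_i)$. Let $G$ be the group they generate, and let $\Phi'=\langle b_0,\dots,b_n\rangle$. Taking $j=0$ shows that $G$ contains the diagonal of $\Phi'$. So
\begin{displaymath}
\Psi=\{x\in\Phi'\mid(x,1)\in G\}
\end{displaymath}
is normal in $\Phi'$. It contains $\tau_j^{-1}b_i\tau_jb_i^{-1}$ for all $i$ and $j$, so each $\tau_j$ is central in $\Phi'/\Psi$. If $W=W'$ in $Q$, then $W(b)$ and $W'(b)$ differ by a product of $\Phi'$-conjugates of the $\tau_j^{\pm1}$. This product is central in $\Phi'/\Psi$. Hence $\gamma_W\equiv\gamma_{W'}$ modulo $\Psi$.

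(2) The quotient of $\Phi$ by the normal closure of the $\tau_j$ is a free product $\langle a_0,a_0'\rangle*Q'$, where
\begin{displaymath}
Q'=\langle a_1,a_1',\dots,a_n,a_n'\mid\tau_1,\dots,\tau_m\rangle.
\end{displaymath}
The two components of each element \eqref{eq:generators} have the same image in this quotient. So it suffices to show that $\gamma_{W'}\gamma_W^{-1}$ has infinite order there.

The homomorphism $Q\to Q'$, $y_i\mapsto b_i$, is injective. To see this, embed $Q$ in $Q^{\bZ}\rtimes\bZ$ as the sequences supported at $0$. Each $y\in Q$ is then the commutator of a step sequence $(\dots,1,1,y^{\pm1},y^{\pm1},\dots)$ and a shift. So this embedding factors through $Q'$.

Thus $z=W'(b)W(b)^{-1}$ is nontrivial in $Q'$. The element $\gamma_{W'}\gamma_W^{-1}$ is conjugate to $z^{-1}b_0^{-1}zb_0$. This is cyclically reduced of length four in the free product, so it has infinite order.
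\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $k$ be a field satisfying \eqref{eq:field} and let $Q$ be a finitely presented group. There are a finitely generated subfield $k_1\subset k$ and an algorithm with the following property. Given a word $W$ in the generators of $Q$, it outputs homogeneous equations over $k_1$ for a smooth projective $k$-rational surface $X_W$, and $X_W$ is isomorphic to $X_{W'}$ over $k$ if and only if $W=W'$ in $Q$.
\end{theorem}

\begin{proof}
By \eqref{eq:field}, the field $k$ contains $k_0=\bQ$ or $k_0=\bF_p(t)$. Apply Construction~\ref{con:S} to the elements \eqref{eq:generators}, and extend scalars to $k$. Let $V_2$ be the blowup of $S$ at $x_1$ and $x_2$. By Lemma~\ref{lem:sigma} it is a $\sigma$-surface, and the exceptional curves $C_i=\bP(T_{x_i})=\bP^1_k$ are fixed curves.

There are separable closed points of $\bP^1_k$ of arbitrarily large degree whose stabilizer in $\PGL_2$ is trivial. Indeed, let $k'/k$ be separable of degree $\mu\ge7$. The tuples of conjugates of the elements of $k'$ are Zariski dense in affine $\mu$-space. A general tuple consists of $\mu$ distinct points with trivial stabilizer, since the $\mu$-element sets with nontrivial stabilizer form a family of dimension at most $3+\mu/2<\mu$.

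Choose such a point $\xi_2\in C_2$, of degree large enough for Theorem~\ref{thm:rigid} to apply to $(V_2,C_2)$. Put $V_1=\Bl_{\xi_2}V_2$, which is again a $\sigma$-surface. Then choose such a point $\xi_1\in C_1$, of degree large enough for Theorem~\ref{thm:rigid} to apply to $(V_1,C_1)$. Define
\begin{displaymath}
X_W=\Bl_{\gamma_W(\xi_1)}V_1.
\end{displaymath}
The surface $V_1$, a projective embedding of it, the parametrization of $C_1$ and the point $\xi_1$ do not depend on $W$. They are defined over a finitely generated field $k_1$. From $W$ one computes the matrix $\gamma_W$, then the ideal of $\gamma_W(\xi_1)$, and then the equations of the blowup by elimination.

Suppose that $W=W'$ in $Q$. By Lemma~\ref{lem:group}(1) and Theorem~\ref{thm:aut}(1), some $g\in\Gamma$ has $\delta(g)=(\gamma_{W'}\gamma_W^{-1},1)$. Its lift to $V_2$ is the identity on $C_2$ and sends $\gamma_W(\xi_1)$ to $\gamma_{W'}(\xi_1)$. So it induces an isomorphism $X_W\to X_{W'}$ over $k$.

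Conversely, suppose that $X_W\simeq X_{W'}$ over $k$. By Theorem~\ref{thm:rigid}, an isomorphism descends to an automorphism of $V_1$ sending $\gamma_W(\xi_1)$ to $\gamma_{W'}(\xi_1)$. By Theorem~\ref{thm:rigid} again, this descends to an automorphism of $V_2$ preserving $\xi_2$. The latter permutes the fixed curves, which are disjoint, so it preserves $C_1$ and $C_2$. It therefore comes from an automorphism $g$ of $S$ fixing $x_1$ and $x_2$. Since $\xi_1$ and $\xi_2$ have trivial stabilizers,
\begin{displaymath}
\delta(g)=(\gamma_{W'}\gamma_W^{-1},1)\quad\text{in }\PGL_2\times\PGL_2.
\end{displaymath}
By Theorem~\ref{thm:aut}(2), a positive power of $g$ lies in $\Gamma$. Recall that $\Phi\times\Phi$ embeds in $\PGL_2\times\PGL_2$. By Theorem~\ref{thm:aut}(1), a positive power of $(\gamma_{W'}\gamma_W^{-1},1)$ then lies in $\langle g_1,\dots,g_q\rangle$. Lemma~\ref{lem:group}(2) gives $W=W'$ in $Q$.
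\end{proof}

\begin{corollary}\label{cor:undecidable}
Let $k$ satisfy \eqref{eq:field}, for example $k=\bQ$. There is a smooth projective rational surface $X$ over $k$ for which no algorithm decides whether a given smooth projective rational surface is isomorphic to $X$ over $k$. This remains true when the coefficients of the input are restricted to a suitable finitely generated subfield of $k$.
\end{corollary}

\begin{proof}
By Novikov \cite{Nov55} and Boone \cite{Boo59}, there is a finitely presented group $Q$ with undecidable word problem. Take for $X$ the surface attached to the empty word.
\end{proof}

\section{Complements}
\label{sec:complements}

\subsection{A single family of surfaces}

Blowing up $\gamma(\xi_1)\subset V_1$ for variable $\gamma$ gives a smooth projective family of surfaces over $\PGL_2$, and all the $X_W$ are fibers of it. Their geometric Picard groups are isomorphic as Galois modules, compatibly with the intersection form and the canonical class.

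So the undecidability does not come from unbounded numerical invariants. For $k=\bQ$ and $Q$ as in Corollary~\ref{cor:undecidable}, the points of $\PGL_2(\bQ)$ whose fiber is isomorphic to the fiber over the identity form a nonrecursive set.

\subsection{Algebraically closed fields}

Theorem~\ref{thm:aut} and Lemma~\ref{lem:group} are unaffected by extending the ground field. The second line of \eqref{eq:field} is needed only to apply Theorem~\ref{thm:rigid}. There, the Galois action forces the curve $L$ to have the same multiplicity at all the geometric points of $\xi$.

Over an algebraically closed field these multiplicities may differ. If one of them dominates the others, then $(K_V\cdot L)^2/L^2$ need not be large, and Lemma~\ref{lem:adjunction} gives no contradiction. We do not know whether $X_W$ and $X_{W'}$ can become isomorphic over $\ol k$ when $W\ne W'$ in $Q$. For this reason we make no claim about smooth projective surfaces over $\ol\bQ$ or $\bC$.

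\begin{thebibliography}{DOYZ26}

\bibitem[BGGP05]{BGGP05}
M.~Baker, E.~Gonz\'alez-Jim\'enez, J.~Gonz\'alez, and B.~Poonen, \emph{Finiteness results for modular curves of genus at least 2}, Amer. J. Math. \textbf{127} (2005), 1325--1387.

\bibitem[Bla08]{Bla08}
J.~Blanc, \emph{On the inertia group of elliptic curves in the Cremona group of the plane}, Michigan Math. J. \textbf{56} (2008), 315--330.

\bibitem[Boo59]{Boo59}
W.~W. Boone, \emph{The word problem}, Ann. of Math. (2) \textbf{70} (1959), 207--265.

\bibitem[DO19]{DO19}
T.-C. Dinh and K.~Oguiso, \emph{A surface with discrete and nonfinitely generated automorphism group}, Duke Math. J. \textbf{168} (2019), 941--966.

\bibitem[DOYZ26]{DOYZ26}
T.-C. Dinh, K.~Oguiso, X.~Yu, and Q.~Zhou, \emph{A rational surface with discrete and non-finitely generated automorphism group}, arXiv:2609.40045.

\bibitem[FJ08]{FJ08}
M.~D. Fried and M.~Jarden, \emph{Field arithmetic}, third ed., Springer, 2008.

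\bibitem[GHK15a]{GHK15a}
M.~Gross, P.~Hacking, and S.~Keel, \emph{Birational geometry of cluster algebras}, Algebr. Geom. \textbf{2} (2015), 137--175.

\bibitem[GHK15b]{GHK15b}
M.~Gross, P.~Hacking, and S.~Keel, \emph{Moduli of surfaces with an anti-canonical cycle}, Compos. Math. \textbf{151} (2015), 265--291.

\bibitem[Isk96]{Isk96}
V.~A. Iskovskikh, \emph{Factorization of birational maps of rational surfaces from the viewpoint of Mori theory}, Russian Math. Surveys \textbf{51} (1996), 585--652.

\bibitem[Les18]{Les18}
J.~Lesieutre, \emph{A projective variety with discrete, non-finitely generated automorphism group}, Invent. Math. \textbf{212} (2018), 189--211.

\bibitem[Loo81]{Loo81}
E.~Looijenga, \emph{Rational surfaces with an anti-canonical cycle}, Ann. of Math. (2) \textbf{114} (1981), 267--322.

\bibitem[Mih58]{Mih58}
K.~A. Mihailova, \emph{The occurrence problem for direct products of groups}, Dokl. Akad. Nauk SSSR \textbf{119} (1958), 1103--1105.

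\bibitem[MM86]{MM86}
Y.~Miyaoka and S.~Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. (2) \textbf{124} (1986), 65--69.

\bibitem[Nov55]{Nov55}
P.~S. Novikov, \emph{On the algorithmic unsolvability of the word problem in group theory}, Trudy Mat. Inst. Steklov. \textbf{44} (1955).

\bibitem[Poo11]{Poo11}
B.~Poonen, \emph{Automorphisms mapping a point into a subvariety}, with an appendix by M.~Aschenbrenner, J. Algebraic Geom. \textbf{20} (2011), 785--794.

\bibitem[Poo14]{Poo14}
B.~Poonen, \emph{Undecidable problems: a sampler}, Interpreting G\"odel, Cambridge Univ. Press, 2014, pp.~211--241.

\bibitem[Tru18]{Tru18}
T.~T. Truong, \emph{Bounded birationality and isomorphism problems are computable}, arXiv:1801.00901.

\bibitem[Yas21]{Yas21}
T.~Yasuda, \emph{The isomorphism problem of projective schemes and related algorithmic problems}, arXiv:2107.09277.

\end{thebibliography}

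\end{document}
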